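\documentclass[12pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{On class groups of nodal threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{Unless stated otherwise, we work over an algebraically closed field $k$ of arbitrary characteristic.}

\begin{document}

\begin{abstract}
We prove that the class group of a hypersurface in $\mathbb{P}^4$ of degree $n\ge 3$ with $N$ nodes has rank at most $1+\frac{N}{n-1}$, in every characteristic. Equality holds for the Segre cubic, for the Burkhardt quartic, and for an infinite series of 3-folds in each odd characteristic. We also prove Cheltsov's factoriality conjecture in positive characteristic, assumed odd in the case of double solids.
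\end{abstract}

\maketitle

\section{Introduction.}
\label{section:introduction}

Let $V\subset\mathbb{P}^4$ be a nodal\footnote{Every singular point is a double point whose projectivized tangent cone is a smooth quadric.} hypersurface of degree $n\ge 3$. Put $\Sigma=\mathrm{Sing}(V)$ and $N=|\Sigma|$. The group $\mathrm{Pic}(V)$ is generated by a hyperplane section $H$ (see \cite{SGA2}). A Weil divisor $Z$ has a local class $a_y(Z)\in\mathbb{Z}$ at each node $y$, and these classes embed $\mathrm{Cl}(V)/\mathrm{Pic}(V)$ into $\mathbb{Z}^{\Sigma}$. The rank $\rho(V)$ of this quotient is called the defect, and $V$ is called factorial if $\rho(V)=0$.

Over $\mathbb{C}$ the defect measures the failure of the nodes to impose independent conditions on forms of degree $2n-5$ (see \cite{Cl83}, \cite{We87}, \cite{Cy01}). Cheltsov used this in \cite{Ch05} to show that $V$ is factorial when $N\le (n-1)^2/4$. He conjectured that $N<(n-1)^2$ is enough, and proved it in \cite{Ch10}. Thus one knows how many nodes are needed to create one new divisor class. We ask how many classes $N$ nodes can create.

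Our main result is the following.

\begin{theorem}
\label{theorem:rank}
The inequality $\rho(V)\le\frac{N}{n-1}$ holds. In particular, $\rho(V)\le\frac{n(n-1)^2}{2}$.
\end{theorem}

\begin{example}
\label{example:classical}
The complex Segre cubic has $N=10$ and $\rho=5$, and the Burkhardt quartic has $N=45$ and $\rho=15$. Both satisfy $\rho=N/(n-1)$. For complex quartics the bound $\rho\le 15$ is due to Kaloghiros \cite{Ka11}, who allows all terminal singularities.
\end{example}

\begin{example}
\label{example:orthogonal}
Let $\mathrm{char}(k)=p>2$, let $q$ be a power of $p$, and let $V$ be given by
$$
x_0^{q+1}+\cdots+x_4^{q+1}=\big(x_0^2+\cdots+x_4^2\big)^{\frac{q+1}{2}}.
$$
Then $V$ is nodal, $N=q^2(q^2+1)/2$ and $\rho(V)=q(q^2+1)/2$. Again $\rho=N/(n-1)$.
\end{example}

\begin{corollary}
\label{corollary:asymptotic}
Suppose that $\mathrm{char}(k)>2$, and let $\rho_n$ be the largest defect of a nodal hypersurface of degree $n$ in $\mathbb{P}^4$. Then $\limsup\rho_n/n^3=1/2$.
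\end{corollary}

We deduce Theorem~\ref{theorem:rank} from an inequality for a single divisor. It says that the failure to be Cartier cannot be concentrated at one node.

\begin{theorem}
\label{theorem:local}
For every Weil divisor $Z$ on $V$ and every node $x\in\Sigma$ we have
$$
(n-2)\,a_x(Z)^2\le\sum_{y\ne x}a_y(Z)^2.
$$
\end{theorem}

This is sharp in every degree, already over $\mathbb{C}$.

\begin{example}
\label{example:planes}
Let $k=\mathbb{C}$, let $f_2(x_1,\ldots,x_4)=0$ be a smooth quadric surface, and let $l_i=0$ be $n$ general tangent planes to it. Let $V$ be given by $f_2G+l_1\cdots l_n=0$, where $G(x_0,\ldots,x_4)$ is a general form of degree $n-2$. Then $V$ is nodal, and equality holds in Theorem~\ref{theorem:local} for $x=(1:0:0:0:0)$ and some non-Cartier divisor $Z$.
\end{example}

Varchenko's bound for the number of nodes of a complex hypersurface in $\mathbb{P}^4$ is $\mathrm{A}_4(n)=n(n-1)(11n^2-27n+22)/24$ (see \cite{Va83}). As a by-product of Theorem~\ref{theorem:rank}, we recover it with a gain of lower order.

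\begin{corollary}
\label{corollary:Varchenko}
If $k=\mathbb{C}$, then $N\le\mathrm{A}_4(n)-\frac{(n-1)(n-3)(n-4)}{24}$.
\end{corollary}

The conjecture in \cite{Ch05} also covers a double cover $X\to\mathbb{P}^3$ branched over a nodal surface $S$ of degree $2r\ge 4$. Over $\mathbb{C}$ this case is settled in \cite{Ch09}, and Kloosterman gave a common proof for $V$ and $X$ in \cite{Kl}. In positive characteristic, Lindner's criterion \cite{Li} allows a number of nodes that is linear in the degree. We prove the sharp statement.

\begin{theorem}
\label{theorem:factorial}
If $N<(n-1)^2$, then $V$ is factorial. If $\mathrm{char}(k)\ne 2$ and $|\mathrm{Sing}(S)|<(2r-1)r$, then $\mathrm{Cl}(X)$ is generated by the pull back of a plane.
\end{theorem}

\begin{remark}
\label{remark:limits}
Only the case of positive characteristic in Theorem~\ref{theorem:factorial} is new, and the commutative algebra in its proof is Kloosterman's. We claim no novelty for the hypersurfaces in the examples. Our results fall short of determining the maximal number of nodes or the maximal defect over $\mathbb{C}$. We do not expect Theorem~\ref{theorem:rank} or Corollary~\ref{corollary:Varchenko} to be sharp over $\mathbb{C}$ when $n\ge 5$.
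\end{remark}

To prove Theorem~\ref{theorem:local}, we take the real divisor class that is most concentrated at $x$ and apply the Hodge index theorem to its restrictions to surfaces in $V$. We use a hyperplane section in Section~\ref{section:planes}, the section by the tangent cone in Section~\ref{section:cone}, and surfaces of large degree that are very singular at the nodes in Section~\ref{section:large}.

\section{Preliminaries.}
\label{section:preliminaries}

Put $q=n-1$. Let $\tilde V\to V$ be the blow up of $\Sigma$, with exceptional divisors $E_y\cong\mathbb{P}^1\times\mathbb{P}^1$. Then $E_y|_{E_y}$ has bidegree $(-1,-1)$. Let $Z\subset V$ be a prime divisor whose proper transform $\tilde Z$ cuts on $E_y$ a curve of bidegree $(\alpha_y,\beta_y)$. Put
$$
\mu_y(Z)=\alpha_y+\beta_y,\qquad a_y(Z)=\alpha_y-\beta_y,\qquad
Z^{\sharp}=\tilde Z+\sum_{y}\frac{\mu_y(Z)}{2}E_y,
$$
and extend these definitions linearly to real divisors. Then $Z^\sharp|_{E_y}$ has bidegree $(a_y/2,-a_y/2)$. If $Z$ is Cartier, then $Z^\sharp$ is its pull back.

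If $Z$ is integral and $a_y(Z)=0$, then $Z^\sharp$ is trivial on the formal neighborhood of $E_y$, because $H^1(\mathcal{O}_{E_y}(j,j))=0$. So $Z$ is Cartier at $y$. Hence $\rho(V)$ is the dimension of the subspace $\mathcal{C}\subset\mathbb{R}^\Sigma$ spanned by the vectors $a(Z)=(a_y(Z))_{y}$.

The next formula is a form of B\'ezout's theorem. Its local terms are the values of Hochster's theta pairing (cf. \cite{Ho81}, \cite{MPSW}).

\begin{lemma}
\label{lemma:Bezout}
For any two divisors $Z_1$ and $Z_2$ on $V$ we have
$$
\deg(Z_1)\deg(Z_2)=n\,Z_1^\sharp\cdot Z_2^\sharp\cdot H+\sum_y a_y(Z_1)a_y(Z_2).
$$
\end{lemma}

\begin{proof}
Let $\tilde{\mathbb{P}}$ be the blow up of $\mathbb{P}^4$ at $\Sigma$, and let $\Lambda_y$ be a plane in the exceptional divisor over $y$. On $\tilde{\mathbb{P}}$ we have numerical equivalences $\tilde Z\equiv\deg(Z)H^2-\sum\mu_y(Z)\Lambda_y$ and $E_y\equiv 2\Lambda_y$. Hence $Z^\sharp\equiv\deg(Z)H^2$. The self-intersection formula for the divisor $\tilde V\subset\tilde{\mathbb{P}}$ gives
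$$
\deg(Z_1)\deg(Z_2)=Z_1^\sharp\cdot Z_2^\sharp\cdot\Big(nH-2\sum E_y\Big),
$$
and $Z_1^\sharp\cdot Z_2^\sharp\cdot E_y=-a_y(Z_1)a_y(Z_2)/2$.
\end{proof}

\begin{lemma}
\label{lemma:polar}
We have $N\le nq^3/2$, and $\sum_y\mu_y(Z)\le q^2\deg(Z)$ for every prime divisor $Z$.
\end{lemma}

\begin{proof}
The partial derivatives of the equation of $V$ generate the maximal ideal at each node and have no other common zeros on $V$. So $P=qH-\sum E_y$ is nef. The claims are the inequalities $P^3\ge0$ and $P^2\cdot\tilde Z\ge 0$.
\end{proof}

Fix a node $x$. Let $g=(g_y)$ be the orthogonal projection to $\mathcal{C}$ of the vector $ne_x\in\mathbb{R}^\Sigma$, and put $\lambda=\lambda_x=g_x$. Then
\begin{equation}
\label{equation:g}
\sum_y g_y^2=n\lambda,\qquad \sum_{y\ne x}g_ya_y(Z)=(n-\lambda)a_x(Z)\quad\text{for all }Z.
\end{equation}
Sections~\ref{section:planes}, \ref{section:cone} and \ref{section:large} contain the proof of the following result.

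\begin{proposition}
\label{proposition:main}
The inequality $\lambda\le n/q$ holds.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{theorem:rank} and \ref{theorem:local}]
By \eqref{equation:g} and the Cauchy--Schwarz inequality,
\begin{equation}
\label{equation:CS}
n\,a_x(Z)^2\le\lambda\sum_y a_y(Z)^2.
\end{equation}
This gives Theorem~\ref{theorem:local}. The trace of the projection to $\mathcal{C}$ is $\rho(V)=\sum_x\lambda_x/n\le N/q$. The second bound in Theorem~\ref{theorem:rank} follows from Lemma~\ref{lemma:polar}.
\end{proof}

Choose a real divisor $Z_0$ of degree zero with $a(Z_0)=g$, and put $D=Z_0^\sharp$. Define a linear function on divisors by
$$
s(Z)=-D^2\cdot Z^\sharp.
$$
Lemma~\ref{lemma:Bezout} gives $D\cdot Z^\sharp\cdot H=-a_x(Z)$ for every $Z$. In particular, $s(Z)=m\lambda$ whenever $Z\sim mH$. Below, a fraction with denominator $\mu_y=0$ is understood to be zero.

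\begin{lemma}
\label{lemma:Hodge}
For a prime divisor $Z$ of degree $\delta$ we have
$$
s(Z)\ge\sum_y\frac{g_y^2}{4}\Big(\mu_y+\frac{a_y^2}{\mu_y}\Big)-\frac{a_x^2}{\delta}.
$$
The summand corresponding to $y$ is at least $g_y^2|a_y|/2$.
\end{lemma}

\begin{proof}
On the surface $\tilde Z$ the classes $H$ and $E_y$ are mutually orthogonal, and
$$
H^2=\delta,\quad E_y^2=-\mu_y,\quad D\cdot H=-a_x,\quad D\cdot E_y=-g_ya_y/2.
$$
The Hodge index theorem on a resolution of $\tilde Z$ gives
$$
D^2\cdot\tilde Z\le\frac{a_x^2}{\delta}-\sum_y\frac{g_y^2a_y^2}{4\mu_y}.
$$
It remains to use $D^2\cdot E_y=-g_y^2/2$.
\end{proof}

Put $E=E_x$ and $A=H-E$. The free linear system $|A|$ gives the projection $\phi:\tilde V\to\mathbb{P}^3$ from $x$, which identifies $E$ with a smooth quadric $Q\subset\mathbb{P}^3$. For a prime divisor $Z$ we have $\deg(Z)-\mu_x(Z)=A^2\cdot\tilde Z\ge0$.

\section{Planes.}
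\label{section:planes}

We first treat the case in which the bound is attained.

\begin{lemma}
\label{lemma:plane}
If $V$ contains a plane through $x$, then $\lambda\le n/q$.
\end{lemma}

\begin{proof}
Let $\Pi$ be such a plane. At each node on $\Pi$ we have $|a_y(\Pi)|=1$. A line on a smooth surface of degree $n$ has self-intersection $2-n$. So Lemma~\ref{lemma:Bezout} shows that $\Pi$ contains exactly $q^2$ nodes.

Write $\Pi=\{u=v=0\}$ and $V=\{uF+vG=0\}$. The functions $u,v,F,G$ are local coordinates at $x$. The hyperplane $v=tu$ cuts out $\Pi+Z_t$, where $Z_t$ is given in this hyperplane by $F+tG=0$. The total space of the family $Z_t$ is a three-dimensional complete intersection in $\mathbb{P}^4\times\mathbb{A}^1$. Outside of a surface it is an open subset of $V$, so it is integral. Its generic fiber has a smooth rational point, namely $x$, and is therefore geometrically integral. Hence $Z_t$ is a prime divisor of degree $q$ for general $t$.

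We have $a(Z_t)=-a(\Pi)$. Lemma~\ref{lemma:Hodge} and \eqref{equation:g} give
$$
\lambda=s(\Pi)+s(Z_t)\ge\sum_{y\in\Pi}g_y^2-1-\frac1q\ge\lambda^2+\frac{(n-\lambda)^2}{q^2-1}-\frac nq.
$$
This is equivalent to $(q\lambda-n)(q^2\lambda-n)\le0$.
\end{proof}

\section{The tangent cone.}
\label{section:cone}

Here we prove Proposition~\ref{proposition:main} for $n\le6$ and prepare the remaining case. Let $K\subset\mathbb{P}^4$ be the cone over $Q$ with vertex $x$, and write $K|_V=\sum\nu_iZ_i$, where the $Z_i$ are distinct prime divisors. Put $\delta_i=\deg(Z_i)$, $\mu_i=\mu_x(Z_i)$ and $a_i=a_x(Z_i)$. Then $\delta_i=\mu_i+2m_i$, where $m_i$ is the degree of $\tilde Z_i\to Q$, and $m_i=0$ exactly when $Z_i$ is a cone with vertex $x$. Put
$$
M=\sum\nu_i\mu_i,\qquad L=\sum\nu_i\frac{a_i^2}{\delta_i},\qquad L'=\sum\nu_i\frac{a_i^2}{\mu_i}.
$$
Then $\sum\nu_ia_i=0$ and $L\le L'\le M\le 2n$. The equation of $K$ vanishes along $E$ to order $M/2\ge3$.

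\begin{lemma}
\label{lemma:norm}
The divisor $B=\sum\nu_i\frac{a_i}{\delta_i}Z_i$ satisfies $a_x(B)=L$ and
$$
\sum_{y\ne x}a_y(B)^2=(n-2)L(n+L/2).
$$
\end{lemma}

\begin{proof}
A general hyperplane cuts $V$ in a smooth surface $Y$, cuts $K$ in a copy of $Q$, and cuts $Z_i$ in an integral curve $C_i$. Since $H=E+A$, the bidegree of $C_i$ on $Q$ is that of $\tilde Z_i|_E$ plus $(m_i,m_i)$. So the cycle $C=\sum\nu_i(a_i/\delta_i)C_i$ has bidegree $(L/2,-L/2)$, and $(C^2)_Q=-L^2/2$.

For $i\ne j$ the number $C_i\cdot C_j$ is the same on $Y$ and on $Q$, being the length of $C_i\cap C_j$. The divisor $\sum\nu_iC_i$ is equivalent to $2H$ on $Y$ and to $nH$ on $Q$. Hence $\nu_i(C_i^2)_Y=\nu_i(C_i^2)_Q-(n-2)\delta_i$, and
$$
(C^2)_Y=-L^2/2-(n-2)L.
$$
Now apply Lemma~\ref{lemma:Bezout} to the divisor $B$, which has degree zero.
\end{proof}

\begin{lemma}
\label{lemma:cone}
Put $\kappa=\frac{L}{(n-2)(n+L/2)}$. Then
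$$
2\lambda\ge\frac{\lambda^2}{4}(M+L')+\kappa(n-\lambda)^2-L+\lambda^2R,
$$
where $R=\frac{(1+L'/2-L/\lambda)^2}{2(n-3)}$ if $M=6$, $n\ge4$ and $\lambda>0$, and $R=0$ otherwise.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lemma:Hodge} to the terms of $2\lambda=\sum\nu_is(Z_i)$. Let $y\ne x$ be a node with $a_y(B)\ne0$. The integers $\nu_ia_y(Z_i)$ are not all zero and have sum zero. So $\sum\nu_i|a_y(Z_i)|\ge2$, and $y$ contributes at least $g_y^2$. By \eqref{equation:g} for $B$, the Cauchy--Schwarz inequality and Lemma~\ref{lemma:norm}, these contributions add up to at least $\kappa(n-\lambda)^2$. This proves the inequality with $R=0$.

Suppose that $M=6$ and $n\ge 4$. Let $\omega$ be the pull back of $\mathcal{O}_Q(1,-1)$ to the divisor $\phi^*(Q)$. This divisor is the sum of $E$, of $\sum\nu_i\tilde Z_i$, and of multiples of the other $E_y$, on which $\omega$ is trivial. The two rulings of $Q$ are rationally equivalent in $\mathbb{P}^3$, so $D\cdot\omega\cdot\phi^*(Q)=0$. Since $D\cdot\omega\cdot E=-\lambda$, we get $\sum\nu_iD\cdot\omega\cdot\tilde Z_i=\lambda$.

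On $\tilde Z_i$ we have $\omega\cdot H=\omega\cdot E=-a_i$ and $\omega^2=-2m_i$. The class
$$
\omega_i=\omega+\frac{a_i}{\delta_i}H-\frac{a_i}{\mu_i}E
$$
on $\tilde Z_i$ is orthogonal to $H$ and to all $E_y$, and $-2m_i\le\omega_i^2\le0$. If $m_i=0$, it is numerically trivial. Otherwise we can include it in the proof of Lemma~\ref{lemma:Hodge}, which increases the lower bound for $s(Z_i)$ by at least $(D\cdot\omega_i)^2/(2m_i)$. Finally,
$$
\sum\nu_iD\cdot\omega_i=\lambda-L+\lambda L'/2,\qquad\sum 2\nu_im_i=2(n-3),
$$
so the total increase is at least $\lambda^2R$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}
\label{lemma:reduction}
Suppose that $\lambda>n/q$. Then $n\ge7$, $\lambda\le4/3$, and $|a_i|\le1$ for all $i$.
\end{lemma}

\begin{proof}
Put $\Psi(z)=(M+L')/4+\kappa(nz-1)^2-Lz^2-2z$. Lemma~\ref{lemma:cone} says that $\Psi(1/\lambda)+R\le0$. The derivative $\Psi'$ is affine and negative at $0$. Moreover,
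$$
\frac12\Psi'(q/n)=\frac Ln-1-\frac{L^2}{2n+L}<0,
$$
which is clear for $L\le n$ and follows from $L^2>2n+L$ for $n<L\le 2n$. So $\Psi$ is strictly decreasing on $[0,q/n]$, and $\Psi(q/n)+R<0$. We rewrite this as
\begin{equation}
\label{equation:chi}
\chi(L)+\frac{L'-L}{4}+R<2-\frac M4,
\end{equation}
where
$$
\chi(t)=\frac t4+\frac2n-\frac{t}{n^2}-\frac{(n-2)t^2}{n(2n+t)}.
$$
For $t\ge 0$ the function $\chi$ is concave, and $\chi(t)-t/4$ is decreasing. We have
\begin{align*}
\chi(3)-\frac12&=\frac{2n^3-17n^2+72n-36}{4n^2(2n+3)},\\
\chi(9/2)-\frac12&=\frac{20n^3-215n^2+648n-324}{8n^2(4n+9)},\\
\chi(6)-\frac18&=\frac{11n^3-95n^2+288n-144}{8n^2(n+3)}.
\end{align*}
All three numerators are positive for $n=3,4,5,6$ and increase for $n\ge6$.

By Lemma~\ref{lemma:plane} no $Z_i$ is a plane. If $Z_i$ is a cone, its base has bidegree $(\alpha,\beta)$ with $\alpha,\beta\ge1$, and $\mu_i-a_i^2/\delta_i=4\alpha\beta/(\alpha+\beta)\ge2$. Otherwise $\delta_i\ge\mu_i+2$. In both cases $\mu_i-a_i^2/\delta_i\ge2\mu_i/(\mu_i+2)$. Hence
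$$
M-L\ge\frac{2M}{M+2}\ge\frac32.
$$

Suppose that $M\ge8$. The concave function $\chi(t)+t/4$ exceeds $13/8$ at $t=6$ and equals $2$ at $t=2n$. Evaluating it at $t=M-3/2$, we get $\chi(M-3/2)>2-M/4$. Also $\chi(0)>0\ge2-M/4$. So $\chi(L)>2-M/4$, which contradicts \eqref{equation:chi}.

Thus $M=6$ and $L\le9/2$, and the right hand side of \eqref{equation:chi} is $1/2$. Since $\chi>1/2$ on $[3,9/2]$, we have $L<3$. If $L'\ge3$, the left hand side of \eqref{equation:chi} is at least $\chi(3)$. Hence $L'<3$.

If $|a_i|\ge2$ for some $i$, the Cauchy--Schwarz inequality applied to $K|_V-Z_i$ gives
$$
L'\ge\frac{a_i^2}{\mu_i}+\frac{a_i^2}{6-\mu_i}\ge3,
$$
because $\mu_i\equiv a_i$ modulo $2$. Therefore $|a_i|\le1$ for all $i$.

If $n\le4$, then $\chi(0)\ge1/2$, so $\chi\ge1/2$ on $[0,3]$, a contradiction. If $n=5$ or $n=6$, then $\chi(1)>1/2$, so $L<1$. Moreover,
$$
R\ge\frac{1+L'-2L/\lambda}{2(n-3)}\ge\frac{1-L}{2(n-3)}.
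$$
The concave function $\chi(t)+\frac{1-t}{2(n-3)}$ is at least $1/2$ at $t=0$ and $t=1$, which again contradicts \eqref{equation:chi}. Hence $n\ge7$.

Finally, $L<3$ implies
$$
\Psi(3/4)\ge\frac{L}{16}\Big(\frac{(3n-4)^2}{(n-2)(n+3/2)}-5\Big)\ge0\ge\Psi(1/\lambda).
$$
Therefore $1/\lambda\ge3/4$.
\end{proof}

\section{Hypersurfaces of degree at least seven.}
\label{section:large}

We now finish the proof of Proposition~\ref{proposition:main}. Suppose that $\lambda>n/q$, so that the conclusions of Lemma~\ref{lemma:reduction} hold. For a prime divisor $Z$ we write $\delta=\deg(Z)$, $\mu=\mu_x(Z)$ and $a=a_x(Z)$. We call $Z$ negative if $\tilde Z^2\cdot A<0$.

\begin{remark}
\label{remark:negative}
There are only finitely many negative divisors of given degree. Indeed, the degree bounds all the numbers $\mu_y$ and $a_y$. If two distinct prime divisors $Z$ and $Z'$ have the same degree and the same numbers $\mu_y$ and $a_y$, then $\tilde Z^2\cdot A=\tilde Z\cdot\tilde Z'\cdot A\ge0$ by Lemma~\ref{lemma:Bezout}.
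\end{remark}

\begin{lemma}
\label{lemma:degree}
Let $Z$ be a prime divisor with $a\ne0$, and put $v=a^2/\mu^2$. Then
$$
\frac{a^2}{\delta}\le\mu\,\frac{1+7v}{16}.
$$
If $Z$ is not negative, then also $a^2/\delta\le2\mu v/\sqrt{n(2+v)}$.
\end{lemma}

\begin{proof}
If $Z\subset K$, then $|a|=1$ and $Z$ is not a plane. So either $\mu=1$ and $\delta\ge2$, or $\delta\ge\mu\ge3$. The first inequality holds in both cases.

If $Z\not\subset K$, then $\phi_*(\tilde Z\cdot\phi^*(Q))$ is a curve on $Q$ of bidegree $(\delta-\mu,\delta-\mu)$ that contains $\tilde Z|_E$. Hence $\delta-\mu\ge(\mu+|a|)/2$. For $t=|a|/\mu$ we get
$$
\frac{a^2}{\mu\delta}\le\frac{2t^2}{3+t}\le\frac{1+7t^2}{16},
$$
because $(1+7t^2)(3+t)-32t^2=(t-1)^2(7t+3)$.

If $Z$ is not negative, then $\tilde Z^2\cdot H\ge\tilde Z^2\cdot E=(\mu^2-a^2)/2$. Lemma~\ref{lemma:Bezout}, the inequality \eqref{equation:CS} and $\lambda\le4/3$ give
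$$
\delta^2\ge\frac{n(\mu^2-a^2)}{2}+\frac{na^2}{\lambda}\ge\frac{n\mu^2(2+v)}{4},
$$
which is the second claim.
\end{proof}

Put $w(Z)=\frac14\sum_yg_y^2\mu_y(Z)$. Let $c_0=0.96$, and let
$$
c=0.85\ \text{ if }7\le n\le9,\qquad c=0.78\ \text{ if }10\le n\le15,\qquad c=2/3\ \text{ if }n\ge16.
$$

\begin{lemma}
\label{lemma:score}
Every prime divisor $Z$ satisfies $s(Z)\ge c\,w(Z)$. If $Z$ is not negative, then $s(Z)\ge c_0w(Z)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:Hodge} we may assume that $a\ne0$. From \eqref{equation:g}, the Cauchy--Schwarz inequality and Lemma~\ref{lemma:polar} we get
$$
\sum_{y\ne x}g_y^2\mu_y\ge\sum_{y\ne x}\frac{g_y^2a_y^2}{\mu_y}\ge\frac{(n-\lambda)^2a^2}{q^2\delta}.
$$
So for $0\le\gamma\le1$, Lemma~\ref{lemma:Hodge} gives
$$
s(Z)-\gamma w(Z)\ge\frac{\lambda^2}{4}\mu(1-\gamma+v)-\Big(1-(2-\gamma)\frac{(n-\lambda)^2}{4q^2}\Big)\frac{a^2}{\delta}.
$$
The right hand side increases with $\lambda\ge1$, because $a^2/\delta\le\mu v$ and $2n\le q^2$. Replacing $\lambda$ by $n/q$, we see that it is enough to prove
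\begin{equation}
\label{equation:goal}
u(1-\gamma+v)\ge\big(1-(2-\gamma)\tau\big)\frac{a^2}{\mu\delta},
\qquad u=\frac{n^2}{4q^2},\quad\tau=\frac{(1-q^{-2})^2}{4}.
\end{equation}
Note that $0.236<\tau<1/4$ and $2u+\tau\ge3/4+1/q$.

Let $\gamma=c$, and use the first bound of Lemma~\ref{lemma:degree}. The resulting inequality is linear in $v\in[0,1]$. At the endpoints it reads
$$
16(1-c)u+(2-c)\tau\ge1,\qquad(2-c)(2u+\tau)\ge1.
$$
The first one holds because $u\ge81/256$ for $n\le9$, and $u>1/4$ always. The second one holds because $(2-c)(3/4+1/q)\ge1$ in each of the three ranges.

Let $\gamma=c_0$, and use the second bound of Lemma~\ref{lemma:degree}. We need
$$
\Big(1+\frac{0.04}{v}\Big)\sqrt{2+v}\ge\frac{2(1-1.04\tau)}{u\sqrt n}.
$$
We have $u\sqrt n>0.9$ for $n\ge7$, so the right hand side is less than $1.68$. The square of the left hand side is at least $2.08+v+0.16/v\ge2.88>1.68^2$.
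\end{proof}

Put $\sigma=\sum_y|g_y|^3$. We now impose at each node a multiplicity proportional to $|g_y|$. The number of conditions is controlled by the movable part of the linear system, to which the better constant $c_0$ applies.

\begin{lemma}
\label{lemma:count}
The following inequality holds:
$$
\frac{n\sigma^2}{16\lambda^3}\le\frac{c+c_0}{2c^2c_0^2}.
$$
\end{lemma}

\begin{proof}
Let $m$ be a large integer. For $t\ge0$ let $F_t\subset H^0(V,\mathcal{O}_V(m))$ consist of the sections that vanish along every $E_y$ to order at least $t|g_y|m$. Put
$$
t_0=\frac{2\lambda}{c_0\sigma},\qquad t_1=\frac{2\lambda}{c\sigma}.
$$

Suppose that $F_t\ne0$. Let $G\subset V$ be the divisor of a general section in $F_t$, and let $\Gamma$ be obtained from $G$ by removing the fixed part of the linear system. By Remark~\ref{remark:negative} no component of $\Gamma$ is negative. Lemma~\ref{lemma:score} gives
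$$
m\lambda=s(G)\ge c\,w(G)+(c_0-c)w(\Gamma).
$$
Since $w(G)\ge t\sigma m/2$, we obtain $t\le t_1$ and
\begin{equation}
\label{equation:movable}
\frac{2w(\Gamma)}{m}\le\sigma t_0\,\frac{t_1-t}{t_1-t_0}.
\end{equation}

Fix a small $\eta>0$. In passing from $F_t$ to $F_{t+\eta}$, new conditions arise only at the nodes with $\mu_y(G)<2(t+\eta)|g_y|m$. Let $\Sigma'$ be the set of these nodes. Regard $F_t$ as a subspace of $H^0(\tilde V,\mathcal{O}(\tilde\Gamma))$. It suffices to impose vanishing to order $j_y=\lceil\eta|g_y|m\rceil$ along $E_y$ for all $y\in\Sigma'$. If $\tilde\Gamma|_{E_y}$ has bidegree $(\alpha,\beta)$, the number of conditions at $y$ is at most
$$
\sum_{i=1}^{j_y}(\alpha+i)(\beta+i)\le j_y\big(\mu_y(\Gamma)/2+j_y\big)^2.
$$
For $y\in\Sigma'$ we have $\mu_y(\Gamma)/(2m)\le(t+\eta)|g_y|$. Therefore
$$
\frac{\dim(F_t/F_{t+\eta})}{m^3}\le\eta\min\Big(\sigma t^2,\ \frac{2t\,w(\Gamma)}{m}\Big)+O(\eta^2)+O(1/m)
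$$
uniformly for $t\le t_1$.

We sum over $t=0,\eta,2\eta,\ldots$, then let $m\to\infty$, and then let $\eta\to0$. Since $\dim(F_0)=nm^3/6+O(m^2)$, the inequality \eqref{equation:movable} gives
$$
\frac n6\le\int_0^{t_0}\sigma t^2\,dt+\int_{t_0}^{t_1}\sigma t_0\,\frac{t(t_1-t)}{t_1-t_0}\,dt=\frac{\sigma t_0t_1(t_0+t_1)}{6}.
$$
This is the required inequality.
\end{proof}

On the other hand, $\sum_{y\ne x}g_y^2=\lambda(n-\lambda)$ and $N\le nq^3/2$. H\"older's inequality gives
$$
\frac{\sigma}{\lambda^{3/2}}\ge\lambda^{3/2}+\frac{(n-\lambda)^{3/2}}{\sqrt{nq^3/2}}.
$$
The right hand side increases with $\lambda\in[1,n]$. Replacing $\lambda$ by $n/q$, we get
$$
\frac{n\sigma^2}{16\lambda^3}\ge r_n^2,\qquad r_n=\frac{n^2}{4q^{3/2}}+\frac{\sqrt2}{4}\big(1-q^{-2}\big)^{3/2}.
$$
The sequence $r_n$ increases for $n\ge7$, and
$$
r_7^2>1.37,\qquad r_{10}^2>1.62,\qquad r_{16}^2>2.1.
$$
In the three corresponding ranges the upper bound of Lemma~\ref{lemma:count} is less than $1.36$, $1.56$ and $1.99$ respectively. This contradiction proves Proposition~\ref{proposition:main}, and with it Theorems~\ref{theorem:rank} and \ref{theorem:local}.

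\section{Examples and consequences.}
\label{section:examples}

In this section we verify Examples~\ref{example:orthogonal} and \ref{example:planes} and prove the two corollaries.

\begin{lemma}
\label{lemma:equality}
If $K|_V$ is a sum of $2n$ planes, then $\lambda_x=n/q$, and equality holds in Theorem~\ref{theorem:local} for the divisor $B$ of Lemma~\ref{lemma:norm}.
\end{lemma}

\begin{proof}
Here $B$ is integral and $L=2n$. Lemma~\ref{lemma:norm} gives $a_x(B)=2n$ and $\sum_{y\ne x}a_y(B)^2=4n^2(n-2)$. Now use \eqref{equation:CS} and Proposition~\ref{proposition:main}.
\end{proof}

Consider Example~\ref{example:orthogonal}, and put $\Phi=\sum x_i^2$. The singular points satisfy $x_i^q=\Phi^{(q-1)/2}x_i$ for all $i$. So they are exactly the points represented by vectors in $\mathbb{F}_q^5$ with $\Phi=1$. There are $q^4+q^2$ such vectors, hence $N=q^2(q^2+1)/2$.

The orthogonal group of $\Phi$ over $\mathbb{F}_q$ preserves $V$ and is transitive on the singular points by Witt's theorem. Near $x=(1:0:0:0:0)$ the equation is
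$$
1+\sum_{i=1}^4x_i^{q+1}=\Big(1+\sum_{i=1}^4x_i^2\Big)^{\frac{q+1}{2}},
$$
so $x$ is a node. The quadric $\sum_{i=1}^4x_i^2=0$ is split over $\mathbb{F}_q$ and contains $2(q+1)$ rational lines. Each of them is totally isotropic and stable under Frobenius, so $\sum_{i=1}^4 x_ix_i^q$ vanishes on it. Hence $K|_V$ consists of $2n$ planes. By Lemma~\ref{lemma:equality} we have $\rho(V)=\sum\lambda_x/n=N/q$. Together with Theorem~\ref{theorem:rank}, this proves Corollary~\ref{corollary:asymptotic}.

Consider Example~\ref{example:planes}. The point $x$ is a node, and $K|_V$ is the sum of the $2n$ planes $f_2=l_1\cdots l_n=0$. By Bertini's theorem $V$ is smooth outside of them. A singular point other than $x$ must lie on one of the lines where two of these planes meet.

On a line $f_2=l_i=l_j=0$ with $i\ne j$, a singular point satisfies $G=0$. It is a node, because $f_2,G,l_i,l_j$ are local coordinates there. Along the line of tangency of $l_i=0$ and $K$ we can write locally $f_2=l_i+bb'$, after rescaling $f_2$ and $G$ by units. The equation becomes $l_i(G+e)+bb'G=0$ for a unit $e$, and the singular points are nodes at the simple zeros of $G+e$. So $V$ is nodal and Lemma~\ref{lemma:equality} applies.

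\begin{proof}[Proof of Corollary~\ref{corollary:Varchenko}]
By \cite{Cy01} we have
$$
h^{1,2}(\tilde V)=\binom{2n-1}{4}-5\binom n4-N+\rho(V).
$$
Hence $N-\rho(V)\le(n-1)(n-2)(11n^2-17n+12)/24$. Theorem~\ref{theorem:rank} now gives $N\le(n-1)^2(11n^2-17n+12)/24$, which is the stated bound.
\end{proof}

\section{Factoriality in positive characteristic.}
\label{section:factoriality}

It remains to prove Theorem~\ref{theorem:factorial}. By \cite{Ch09} and \cite{Ch10} we may assume that $\mathrm{char}(k)=p>0$. The following lemma and its proof are taken from \cite{Kl}. We include the proof to show that it works over any field.

\begin{lemma}
\label{lemma:points}
Let $2\le l\le m$, and let $\Xi$ be a set of fewer than $ml$ points in a projective space. Suppose that the forms of degree $m$ vanishing on $\Xi$ have finitely many common zeros. Then $\Xi$ imposes independent conditions on forms of degree $m+l-3$.
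\end{lemma}

\begin{proof}
Suppose not, and put $e=m+l-2$. The quotient of the coordinate ring of $\Xi$ by a general linear form has dimension $|\Xi|$ and is non-zero in degree $e$. So it has a graded Gorenstein quotient of socle degree $e$. The Hilbert function $h$ of this quotient satisfies $h(i)=h(e-i)$, and its ideal has no base points in degree $m$.

If $h(i)\le i$, then $h(i+1)\le h(i)$ by Macaulay's theorem. If in addition $i\ge m-1$ and $h(i)>0$, this inequality is strict by Gotzmann's persistence theorem \cite{Go78}. Since $h(e)=1$, we get $h(i)\ge e-i+1$ for $m-1\le i\le e$. Macaulay's theorem then gives $h(i)\ge l$ for $l-1\le i\le m-1$. By symmetry $|\Xi|\ge\sum h(i)\ge ml$, a contradiction.
\end{proof}

The partial derivatives of the equation of $V$, or of $S$, have finitely many common zeros in the ambient space, even if $p$ divides the degree. Indeed, a curve of common zeros would meet the hypersurface at a node, where the derivatives generate the maximal ideal. So Lemma~\ref{lemma:points} applies with $m=l=n-1$ for $V$, and with $m=2r-1$ and $l=r$ for $S$.

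Let $W=V$ and $d=n$, or let $W=X$ and $d=2r$. Then $\omega_W(d)$ is $\mathcal{O}_W(2n-5)$ or $\mathcal{O}_W(3r-4)$ respectively. Under the hypotheses of Theorem~\ref{theorem:factorial}, the nodes of $W$ therefore impose independent conditions on the sections of $\omega_W(j)$ for all $j\ge d$. Let $U$ be the smooth locus of $W$.

\begin{lemma}
\label{lemma:forms}
We have $H^0(U,\Omega^1_U)=H^0(U,\Omega^2_U)=0$ and $\dim H^1(U,\Omega^1_U)\le1$.
\end{lemma}

\begin{proof}
The 3-fold $W$ is a divisor in $\mathbb{P}^4$ or in the total space of $\mathcal{O}_{\mathbb{P}^3}(r)$. Let $\mathcal{E}$ be the restriction to $W$ of the cotangent bundle of this 4-fold. We have $H^1(W,\mathcal{O}(j))=H^2(W,\mathcal{O}(j))=0$ for all $j$. The Euler sequence gives
$$
H^0(\mathcal{E})=H^0(\Lambda^2\mathcal{E})=H^1(\mathcal{E}(-d))=0,\qquad\dim H^1(\mathcal{E})\le1.
$$
Since $W$ has depth $3$ at the nodes, the groups $H^0$ and $H^1$ of a vector bundle do not change under restriction to $U$. On $U$ there are exact sequences
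\begin{gather*}
0\to\mathcal{O}(-d)\to\mathcal{E}\to\Omega^1_U\to0,\\
0\to\Omega^1_U(-d)\to\Lambda^2\mathcal{E}\to\Omega^2_U\to0.
\end{gather*}
All the claims follow once we show that the connecting map
$$
H^1(U,\Omega^1_U(d-j))\to H^2(U,\mathcal{O}(-j))
$$
is zero for $j\ge d$.

Its target is the kernel of $\bigoplus_yH^3_y(\mathcal{O}(-j))\to H^3(W,\mathcal{O}(-j))$. An element of its image maps to zero in $\bigoplus_yH^3_y(\mathcal{E}(d-j))$. So its component at $y$ is killed by the derivatives of a local equation of $W$, and hence by the maximal ideal. By duality such a component acts on $H^0(W,\omega_W(j))$ as a multiple of evaluation at $y$. These evaluations are linearly independent, so the element is zero.
\end{proof}

Let $\mathcal{Z}^1\subset\Omega^1_U$ be the sheaf of closed forms, and let $C$ be the Cartier operator. In the \'etale topology there is an exact sequence
$$
0\to\mathcal{O}_U^*/\mathcal{O}_U^{*p}\xrightarrow{\ d\log\ }\mathcal{Z}^1\xrightarrow{\ 1-C\ }\Omega^1_U\to0
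$$
(see \cite{Il79}). Since $H^0(U,\Omega^1_U)=0$, the group $\mathrm{Pic}(U)/p$ embeds into the kernel of
$$
1-C:H^1(U,\mathcal{Z}^1)\to H^1(U,\Omega^1_U).
$$
Since $H^0(U,\Omega^2_U)=0$, the linear map induced by the inclusion $\mathcal{Z}^1\subset\Omega^1_U$ is injective. The map $C$ is $p^{-1}$-linear, and both spaces have dimension at most one. So the kernel has at most $p$ elements.

On the other hand, $\mathrm{Pic}(W)$ is generated by $\mathcal{O}_W(1)$. This is the Lefschetz theorem of \cite{SGA2} for $V$, and its weighted version \cite{Mo75} for $X$. The quotient $\mathrm{Cl}(W)/\mathrm{Pic}(W)$ is free of some finite rank $\rho$, so $\mathrm{Pic}(U)=\mathrm{Cl}(W)\cong\mathbb{Z}^{1+\rho}$. Hence $\rho=0$, which completes the proof of Theorem~\ref{theorem:factorial}.

\end{document}
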